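# Comparison principle and a sharp existence theorem for horizontal mean curvature flow in the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which bounded $C^2$ domains of the first Heisenberg group admit an arrival time for horizontal mean curvature flow. They are those with nonnegative horizontal mean curvature and finitely many characteristic points. The arrival time is unique, and we give sharp Lipschitz and Hölder estimates for it. The main tool is a comparison principle for the level-set equation with no symmetry assumption, which was an open problem.

## 1. Introduction

### Setting

Write points of $\mathbb H=\mathbb R^2\times\mathbb R$ as $p=(\xi,z)$ with $\xi=(x,y)$. Put $J(x,y)=(-y,x)$ and $\xi\wedge\xi'=J\xi\cdot\xi'$. The group law is
$$(\xi,z)(\xi',z')=(\xi+\xi',\,z+z'+\tfrac12\xi\wedge\xi').$$
Let $X=\partial_x-\frac y2\partial_z$ and $Y=\partial_y+\frac x2\partial_z$. We write $\nabla\phi=(X\phi,Y\phi)$ for the horizontal gradient and $\nabla^2\phi$ for the symmetrized horizontal Hessian. The symbols $D$ and $|\cdot|$ are Euclidean. The right-invariant gradient is $\tilde\nabla=(\partial_x+\frac y2\partial_z,\ \partial_y-\frac x2\partial_z)$, and $\tilde d$ is its sub-Riemannian distance.

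Where $\nabla\phi\ne0$, set
$$\mathcal M^\pm\phi=\mathcal M\phi=\nabla^2\phi(\tau,\tau),\qquad \tau=J\nabla\phi/|\nabla\phi|.$$
Where $\nabla\phi=0$, let $\mathcal M^+\phi$ and $\mathcal M^-\phi$ be the maximum and minimum of $\operatorname{tr}\nabla^2\phi-\nabla^2\phi(\eta,\eta)$ over $|\eta|\le1$. The level-set equation and the arrival time problem are
$$w_t=\mathcal Mw, \tag{P}$$
$$\mathcal Mu=-1\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{D}$$

We use the viscosity solutions of [CC, BFF]. An upper semicontinuous $w$ is a subsolution of (P) if $\phi_t\le\mathcal M^+\phi$ at every local maximum of $w-\phi$, for $\phi\in C^2$. A function $w$ is a supersolution if $-w$ is a subsolution. A function $u$ is a sub- or supersolution of $\mathcal Mu=-1$ if $u(p)-t$ is one of (P). Solutions of (D) belong to $C(\overline\Omega)$.

For a bounded open set $\Omega$ with $C^2$ boundary, $\rho$ denotes a $C^2$ defining function, positive in $\Omega$. The characteristic set is $\mathcal C=\partial\Omega\cap\{\nabla\rho=0\}$. On $\partial\Omega\setminus\mathcal C$, the horizontal mean curvature is $H=-\mathcal M\rho/|\nabla\rho|$.

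### Previous results

Bombardieri, Fogagnolo and Franceschi [BFF, Theorem 1.1] prove that (D) has a $\tilde d$-Lipschitz solution in two cases:

* (A) $\partial\Omega$ is an axisymmetric sphere and $H$ has a continuous positive extension to $\partial\Omega$.
* (B) $\mathcal C=\emptyset$ and $H>0$.

They do not prove uniqueness.

Existence for (P) is known [CC, DDR], but comparison is known only in special cases. Capogna and Citti [CC] assume that the initial data satisfy $w(\xi,z,0)\le v(\xi,z',0)$ for all $z,z'$. Ferrari, Liu and Manfredi [FLM] assume axisymmetry. Baspinar and Citti [BC] use a more restrictive notion of solution, with $\eta=0$ at singular points. Kijowski, Liu, Zhang and Zhou [KLZZ] record the general comparison principle as open and assume it as their hypothesis (CP).

### New results

**Theorem 1.** *Let $\Omega\subset\mathbb H$ be a bounded open set with $C^2$ boundary. The following are equivalent.*

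1. *Problem (D) has a solution.*
2. *$H\ge0$ on $\partial\Omega\setminus\mathcal C$, and $\mathcal C$ is finite.*
3. *$\nabla^2\rho(p)(v,v)\le0$ whenever $p\in\partial\Omega$ and $\nabla\rho(p)\cdot v=0$.*

*The solution is unique.*

This contains (A) and (B), since in case (A) the set $\mathcal C$ consists of the two poles. It needs no symmetry, strict positivity or upper bound for $H$. For example, it covers every Euclidean convex $C^2$ domain, including the Korányi ball.

Finiteness of $\mathcal C$ cannot be dropped. Section 6 gives a $C^2$ domain with $H\ge c>0$ on $\partial\Omega\setminus\mathcal C$ for which (D) has no solution.

**Theorem 2 (comparison).** *Let $\Omega\subset\mathbb H$ be any open set.*

*(a) Let $w$ and $-v$ be upper semicontinuous on $\overline\Omega\times[0,T)$, with $w$ a subsolution and $v$ a supersolution of (P) in $\Omega\times(0,T)$. Suppose $w\le v$ at $t=0$ and on $\partial\Omega\times[0,T)$. If $\Omega$ is unbounded, suppose also that $\limsup_{|p|\to\infty}\sup_{t\le T'}(w-v)\le0$ for each $T'<T$. Then $w\le v$.*

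*(b) Let $\Omega$ be bounded. Let $u$ and $-v$ be upper semicontinuous on $\overline\Omega$, with $u$ a subsolution and $v$ a supersolution of $\mathcal Mu=-1$ in $\Omega$. If $u\le v$ on $\partial\Omega$, then $u\le v$.*

Part (a) with $\Omega=\mathbb H$ proves (CP).

**Theorem 3 (regularity).** *Let $u$ be the solution in Theorem 1.*

*(a) For $\Lambda>0$, $u$ is $\Lambda$-Lipschitz for $\tilde d$ if and only if $|\tilde\nabla\rho|\le\Lambda H|\nabla\rho|$ on $\partial\Omega\setminus\mathcal C$.*

*(b) $u$ is Euclidean Lipschitz if and only if $\inf_{\partial\Omega\setminus\mathcal C}H|\nabla\rho|>0$.*

*(c) If $\inf H>0$, then $u\in C^{0,2/3}(\overline\Omega)$ in the Euclidean sense. The exponent is optimal for the Pansu ball.*

In case (A) we have $|\tilde\nabla\rho|=|\nabla\rho|$ on $\partial\Omega$, so the best $\tilde d$-Lipschitz constant is $1/\inf H$. In case (B) the solution is even Euclidean Lipschitz. In general $\tilde d$-Lipschitz continuity fails: by (a), it fails for every left translate of the Pansu ball off the $z$-axis.

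Theorem 2 rests on two new steps. A logarithmic barrier shows that a flow cannot advance at a characteristic contact point where the test function has a negative direction (Lemma 2.2). Then, by varying the left translation between two flows, we show that the remaining contacts would contradict the non-integrability of the horizontal distribution (Proposition 3.2). The last part of that argument is a discrete form of the reasoning behind the smallness of characteristic sets; compare [Ba].

## 2. Weak flows

For $v\in\mathbb R^2$ let $\sigma_pv=(v,\frac12\xi\wedge v)$. The horizontal line $r\mapsto p\,(rv,0)=p+r\sigma_pv$ is a Euclidean line. The first two derivatives of $\phi$ along it are $\nabla\phi\cdot v$ and $\nabla^2\phi(v,v)=D^2\phi(\sigma_pv,\sigma_pv)$.

The operator $\mathcal M^+$ is upper semicontinuous in $(\nabla\phi,\nabla^2\phi)$. It is invariant under left translations, rotations about the $z$-axis, and the automorphism $(x,y,z)\mapsto(x,-y,-z)$, which we call the reflection. Moreover:

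* $\mathcal M^+\phi\ge\nabla^2\phi(v,v)$ for every unit $v\perp\nabla\phi$;
* $\mathcal M^+\phi\le-c$ if $\nabla^2\phi\le-cI$ and $c\ge0$;
* $\mathcal M^+(\theta\circ\phi)=\theta'(\phi)\,\mathcal M^+\phi$ if $\theta'>0$.

The next definition is a version of Ilmanen's set-theoretic subsolutions [I].

**Definition.** Let $O\subset\mathbb H\times\mathbb R$ be open. A relatively closed set $K\subset O$ is a *weak flow* in $O$ if $\phi_t\le\mathcal M^+\phi$ at every local minimum of $\phi|_K$, for every $\phi$ that is $C^2$ near that point.

**Lemma 2.1.** *(a) If $w$ is a subsolution of (P) in $O$, then $\{w\ge c\}$ is a weak flow. If $w$ is a supersolution, then $\{w\le c\}$ is a weak flow.*

*(b) If $K$ is a weak flow and $\phi|_{K\cap\{t\le t_0\}}$ has a local minimum at $P=(p_0,t_0)$, then $\phi_t\le\mathcal M^+\phi$ at $P$.*

*Proof.* In both parts let $P$ be the minimum point. Adding a constant and $|\cdot-P|^4$ to $\phi$, we may assume that $\phi(P)=0$ and that the minimum is strict within a closed ball $B$ about $P$.

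(a) It suffices to treat subsolutions. Let $\theta_j(r)=(1-e^{-j(r-c)})/j$. Let $P_j$ maximize $\theta_j(w)-\phi$ on $B$, with value $m_j\ge0$. Then $\phi(P_j)\le1/j$. Also $\theta_j(w(P_j))$ is bounded below, so $\liminf w(P_j)\ge c$. Hence $P_j\to P$. For large $j$, the function $w-\theta_j^{-1}(\phi+m_j)$ has a local maximum at $P_j$. This gives $\phi_t\le\mathcal M^+\phi$ at $P_j$, and we pass to the limit.

(b) The minimum points of $\phi+j(t-t_0)_+^3$ on $K\cap B$ converge to $P$. For large $j$ they satisfy $\phi_t\le\phi_t+3j(t-t_0)_+^2\le\mathcal M^+\phi$. Pass to the limit. ∎

In particular, $\{t\le u(p)\}$ is a weak flow if $u$ is a subsolution of $\mathcal Mu=-1$, and $\{t\ge u(p)\}$ is a weak flow if $u$ is a supersolution.

**Lemma 2.2.** *Let $K$ be a weak flow and let $\phi|_K$ have a local minimum at $P$. If $\nabla\phi=0$, $\phi_z\ne0$ and $\phi_t>0$ at $P$, then $\nabla^2\phi(P)\ge0$.*

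*Proof.* Suppose not. Using the symmetries and normalizing $\phi$, we may assume $P=0$, $\phi(0)=0$, $\phi_z(0)=-1$ and $\phi_{xx}(0)<0$. Near $0$ we then have $K\subset\{z\le f(\xi,t)\}$, where $f\in C^2$ and
$$f(0)=0,\quad D_\xi f(0)=0,\quad f_t(0)>0,\quad f_{xx}(0)<0.$$
Put $\zeta=z-xy/2$ and $s=y^2/2$. By Taylor's formula and Young's inequality, there are $\varepsilon,\delta\in(0,1)$ and $C>0$ such that
$$\zeta\le-\varepsilon x^2+Cs+2\varepsilon t \tag{2.1}$$
on the compact set $K_0=K\cap\{|x|,|y|,|\zeta|\le\delta,\ -\delta\le t\le0\}$.

In the coordinates $(x,y,\zeta)$ we have $X=\partial_x-y\partial_\zeta$ and $Y=\partial_y$. A function $\Phi=h(s)+\varepsilon t-\zeta$ therefore satisfies
$$\nabla\Phi=y\,(1,h'),\qquad \nabla^2\Phi=\begin{pmatrix}0&1/2\\1/2&h'+2sh''\end{pmatrix},\qquad \mathcal M\Phi=\frac{2sh''}{1+h'^2}\quad(y\neq0).$$
On the interval $I_\varepsilon=(e^{-2\pi/\varepsilon},e^{2\pi/\varepsilon})$, define $h$ by $h(1)=0$ and $h'(s)=\tan(\frac\varepsilon4\log s)$. Then $h\ge0$, and $h\to+\infty$ at both ends of $I_\varepsilon$. For $\lambda>0$ set
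$$\Phi^\lambda=\lambda h(s/\lambda)+\varepsilon t-\zeta\qquad\text{on }\{s\in\lambda I_\varepsilon\}.$$
Its horizontal gradient never vanishes, and $\mathcal M\Phi^\lambda=\varepsilon/2<\Phi^\lambda_t$.

If $K_0\cap\{s\in\lambda I_\varepsilon\}$ is nonempty, $\Phi^\lambda$ attains its minimum on it. For small $\lambda$ this set misses the faces $|y|=\delta$ and $\zeta=\delta$, by (2.1). By Lemma 2.1(b), a minimum point must then satisfy $|x|=\delta$, $t=-\delta$ or $\zeta=-\delta$. In the first two cases, (2.1) gives
$$\Phi^\lambda\ge\varepsilon x^2+\varepsilon|t|-Cs\ge\varepsilon\delta^2/2$$
for small $\lambda$. In the third case $\Phi^\lambda\ge(1-\varepsilon)\delta$. So there are $\kappa,\lambda_0>0$ such that $\Phi^\lambda\ge\kappa$ on $K_0\cap\{s\in\lambda I_\varepsilon\}$ for all $\lambda<\lambda_0$.

Taking $\lambda=s$ gives $\varepsilon t-\zeta\ge\kappa$ on $K_0\cap\{0<s<\lambda_0\}$. Hence $K_0\subset\{y=0\}$ near the origin. By (2.1), the function $\Phi=\varepsilon t-\zeta+y$ has a local minimum on $K_0$ at the origin. There $\nabla\Phi=(0,1)$ and $\mathcal M\Phi=0<\Phi_t$. This contradicts Lemma 2.1(b). ∎

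## 3. Avoidance and comparison

Let $K_1,K_2$ be weak flows, and write points of $K_1\times K_2$ as $P=(p,t,p',t')$. We use test functions of the form
$$\Psi(P)=\psi(p\,p'^{-1},t,t'),\qquad\psi\in C^2.$$
Call $P$ *bad for $\Psi$* if it is a local minimum of $\Psi$ on $K_1\times K_2$ and $\Psi_t+\Psi_{t'}>0$ at $P$.

Replacing $p$ by $p(rv,0)$ changes $pp'^{-1}$ in the same way as replacing $p'$ by $p'(-rv,0)$. Vertical translations are central. Hence
$$\nabla_p\Psi=-\nabla_{p'}\Psi,\qquad\nabla_p^2\Psi=\nabla^2_{p'}\Psi,\qquad\Psi_z=-\Psi_{z'}=\psi_z. \tag{3.1}$$

**Lemma 3.1.** *At a bad point, $\nabla_p\Psi=0$. If also $\psi_z\ne0$, then $\nabla_p^2\Psi\ge0$.*

*Proof.* Suppose $\nabla_p\Psi\ne0$, and let $v$ be a unit vector orthogonal to it. Put $V_1=(\sigma_pv,0)$, $V_2=(\sigma_{p'}v,0)$ and $V=(V_1,V_2)$. The function $\Psi$ is constant on the line through $P$ with direction $V$, so $D^2\Psi(V,V)=0$.

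Apply the theorem of sums [CIL, Theorem 3.2] to the zero functions on the locally compact sets $K_1,K_2$. For each $\kappa>0$ it gives symmetric matrices $A_1,A_2$ with
$$\operatorname{diag}(A_1,A_2)\le D^2\Psi+\kappa(D^2\Psi)^2,$$
such that $(D_{(p,t)}\Psi,A_1)$ and $(D_{(p',t')}\Psi,A_2)$ are limiting superjets of $0$ relative to $K_1$ and $K_2$. Such jets are limits of 2-jets of test functions at local minima on $K_i$. Since $\mathcal M$ is continuous where the horizontal gradient is nonzero,
$$\Psi_t+\Psi_{t'}\le A_1(V_1,V_1)+A_2(V_2,V_2)\le\kappa|D^2\Psi\,V|^2.$$
Letting $\kappa\to0$ gives a contradiction.

For the second claim, one of $\Psi_t,\Psi_{t'}$ is positive. Apply Lemma 2.2 to the corresponding flow, with the other variables frozen, and use (3.1). ∎

**Proposition 3.2.** *At a bad point, $\psi_z=0$.*

*Proof.* Suppose $\bar P$ is bad and $\psi_z\ne0$. Reflecting both flows if necessary, assume $\psi_z<0$. Write
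$$pp'^{-1}=(a,Z),\qquad a=\xi-\xi',\qquad Z=z-z'-\tfrac12\xi\wedge\xi'.$$

*Step 1: a family of bad points.* By the implicit function theorem, $Z\le F(a,t,t')$ on $K_1\times K_2$ near $\bar P$, with equality at $\bar P$. Here $F\in C^2$ and $F_t+F_{t'}>0$. For large $L>0$, in a punctured neighbourhood of $(\bar a,\bar t,\bar t')$, the function $F$ lies strictly below its affine Taylor polynomial plus $\frac L2|(a,t,t')-(\bar a,\bar t,\bar t')|^2$.

We thus obtain quadratic polynomials $\alpha,\beta$, a vector $\bar b\in\mathbb R^2$, and a compact neighbourhood $N=N_1\times N_2$ of $\bar P$ in $K_1\times K_2$ with the following properties. First, $\dot\alpha(t)+\dot\beta(t')>0$ on $N$. Second, the functions
$$G_b=Z-\tfrac L2|a|^2+b\cdot a-\alpha(t)-\beta(t'),\qquad b\in\mathbb R^2,$$
satisfy $G_{\bar b}\le0=G_{\bar b}(\bar P)$ on $N$, and equality forces $(a,Z,t,t')=(\bar a,\bar Z,\bar t,\bar t')$.

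Any maximum point of $G_b$ in the relative interior of $N$ is bad for $-G_b$. By Lemma 3.1 it satisfies $\nabla_pG_b=0$, that is,
$$\tfrac12J(\xi+\xi')=La-b,\qquad\text{or equivalently}\qquad J\xi=La+\tfrac12Ja-b. \tag{3.2}$$
So an interior maximum point of $G_{\bar b}$ differs from $\bar P$ only by adding the same number $h$ to $z$ and $z'$. Pairing either half of it with the other half of $\bar P$ gives points of $N$ where $G_{\bar b}=\pm h$. Hence $h=0$.

After shrinking $N_1$ and $N_2$, the point $\bar P$ is the only maximum point of $G_{\bar b}$ on $N$. For $b$ near $\bar b$, every maximum point of $G_b$ on $N$ is then interior and satisfies (3.2). Choose one, $P_b$, and mark its coordinates with the subscript $b$.

*Step 2: the contact point moves nondegenerately.* The function $m(b)=\max_NG_b$ is convex, and $a_b\in\partial m(b)$. By Alexandrov's theorem [V, Theorem 14.25], at almost every point $m$ has a second-order expansion and $\partial m$ has the corresponding first-order expansion. So there are $b_0$ near $\bar b$ and a symmetric matrix $Q\ge0$ such that, with $a_0=a_{b_0}$,
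$$m(b_0+e)=m(b_0)+a_0\cdot e+\tfrac12Qe\cdot e+o(|e|^2),\qquad a_{b_0+e}=a_0+Qe+o(|e|).$$

Let $R=Q+\varepsilon I$ with $\varepsilon>0$. For small $e$ we have, on $N$,
$$G_{b_0}+a\cdot e\le m(b_0)+a_0\cdot e+\tfrac12Re\cdot e.$$
Near $P_{b_0}$ we may take $e=R^{-1}(a-a_0)$. This shows that $P_{b_0}$ is bad for
$$\hat\Psi=-G_{b_0}-\tfrac12R^{-1}(a-a_0)\cdot(a-a_0).$$
Since $Z$ is affine in $p$, we have $\nabla_p^2\hat\Psi=LI-R^{-1}$. By Lemma 3.1 this matrix is nonnegative. Letting $\varepsilon\to0$, we find that the eigenvalues $q_1,q_2$ of $Q$ are at least $1/L$.

By (3.2), the map $b\mapsto\xi_b$ is differentiable at $b_0$, with differential $S=-J(LQ-I+\frac12JQ)$. Computing in an eigenbasis of $Q$ gives
$$\det S=(Lq_1-1)(Lq_2-1)+\tfrac14q_1q_2>0.$$

*Step 3: a loop of contact points.* Put $\theta_b=z_b-\alpha(t_b)$. For $b,c$ near $\bar b$, the point $(p_c,t_c,p'_b,t'_b)$ belongs to $N$, so the value of $G_b$ there is at most $G_b(P_b)$. Expanding this inequality and using (3.2) gives
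$$\theta_c-\theta_b\le\tfrac12\,\xi_b\wedge\xi_c+\tfrac L2|\xi_c-\xi_b|^2. \tag{3.3}$$

Fix $n\ge3$, and let $e_j=(\cos\frac{2\pi j}n,-\sin\frac{2\pi j}n)$ for $j\in\mathbb Z/n\mathbb Z$. The parameters $b_0+rS^{-1}e_j$ give points $\xi_j=\xi_{b_0}+re_j+o(r)$. Summing (3.3) around this cycle,
$$0\le\sum_j\big(\xi_j\wedge\xi_{j+1}+L|\xi_{j+1}-\xi_j|^2\big).$$
The sum is unchanged if all $\xi_j$ are translated by the same vector. Dividing by $nr^2$ and letting $r\to0$ gives
$$0\le-\sin(2\pi/n)+4L\sin^2(\pi/n).$$
This is false for large $n$. ∎

**Theorem 3.3 (avoidance).** *Let $K_1,K_2$ be weak flows in $O$, and let $T\in\mathbb R$. If $K_1\cap K_2\cap\{t\le T\}$ is compact, then it is empty.*

*Proof.* Suppose this set $A$ is compact and nonempty. Let $B\subset O$ be a compact neighbourhood of $A$. Minimize
$$\Psi=j\,|pp'^{-1}|^4+j(t-t')^2+t$$
over $(K_1\cap B)\times(K_2\cap B)$. The minimum is at most $T$. As $j\to\infty$, minimum points therefore accumulate only on the diagonal of $A\times A$. For large $j$ they are local minima on $K_1\times K_2$, and they are bad because $\Psi_t+\Psi_{t'}=1$.

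Lemma 3.1 and Proposition 3.2 give $D_p\Psi=0$, which forces $p=p'$. All spatial derivatives of $\Psi$ of order one and two then vanish. The definition of a weak flow gives $\Psi_t\le0$ and $\Psi_{t'}\le0$, a contradiction. ∎

**Proof of Theorem 2.** (a) Suppose $v<c_2<c_1<w$ at some point $(p,T')$. By hypothesis, $\{w\ge c_1\}\cap\{v\le c_2\}\cap\{t\le T'\}$ is a nonempty compact subset of $\Omega\times(0,T)$. This contradicts Lemma 2.1(a) and Theorem 3.3.

(b) For $\varepsilon>0$, the weak flows $\{t\le u\}$ and $\{t\ge v+\varepsilon\}$ in $\Omega\times\mathbb R$ have compact intersection. So they are disjoint, which means $u<v+\varepsilon$. ∎

**Corollary 3.4.** *Let $u$ be a supersolution of $\mathcal Mu=-1$ in $\Omega$. On every closed horizontal segment in $\Omega$, the minimum of $u$ is attained at an endpoint.*

*Proof.* Let $S$ be the open segment, with unit direction $v$ and endpoints $p_1,p_2$. The set $S\times\mathbb R$ is a weak flow in $(\Omega\setminus\{p_1,p_2\})\times\mathbb R$. Indeed, at a local minimum on it we have $\phi_t=0$, $\nabla\phi\cdot v=0$ and $\nabla^2\phi(v,v)\ge0$.

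If $T=\min_{\overline S}u<\min_iu(p_i)$, then $(S\times\mathbb R)\cap\{u\le t\le T\}$ is compact and nonempty. This contradicts Theorem 3.3. ∎

A related statement, under a stronger condition at characteristic points, is in [KLZZ, Theorem 1.1].

## 4. Proof of Theorem 1

Uniqueness follows from Theorem 2(b). Condition (3) is a sign condition on the Euclidean second fundamental form, so it does not depend on $\rho$. We use two kinds of local defining functions.

*Normal form.* Given a characteristic point, apply a left translation and possibly the reflection so that it is the origin and $\Omega=\{z<f(\xi)\}$ nearby. Then $f(0)=0$ and $Df(0)=0$. For $\rho=f(\xi)-z$ we have
$$\nabla\rho=Df-\tfrac12J\xi,\qquad\nabla^2\rho=D^2f,$$
both independent of $z$.

*Adapted defining functions.* For $e\in\mathbb R^3$, the map $r\mapsto re$ is a one-parameter subgroup. Put $E_e\phi(p)=\frac d{dr}\big|_{r=0}\phi((re)p)$. At each point these right-invariant fields span $\mathbb R^3$. If $p\in\partial\Omega$ and $E_e\rho(p)>0$, the formula
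$$\rho_e((re)q)=r\qquad(q\in\partial\Omega)$$
gives a $C^2$ defining function near $p$. By left invariance, $\nabla\rho_e$ and $\nabla^2\rho_e$ are constant along the curves $r\mapsto(re)q$.

### 4.1. Equivalence of (2) and (3)

Assume (3). Then $H\ge0$. In normal form $D^2f(0)\le0$, so
$$\det(D^2f(0)-\tfrac12J)=\det D^2f(0)+\tfrac14>0.$$
Hence, for some $c_0>0$,
$$|\nabla\rho|\ge c_0|\xi|\quad\text{near the origin}. \tag{4.1}$$
Thus the compact set $\mathcal C$ is discrete, and so finite.

Assume (2). Only characteristic points need checking. Suppose that, in normal form, $D^2f(0)(v,v)>0$ for a unit vector $v$. The function $\xi\mapsto\nabla\rho\cdot v$ has derivative $D^2f(0)(v,v)\neq0$ in the direction $v$ at $0$. Its zero set is therefore a $C^1$ curve through $0$. Since $\mathcal C$ is finite, there are noncharacteristic boundary points over this curve arbitrarily near $0$. At those points $\tau=\pm v$, so $H<0$, a contradiction. (Compare the analysis of singular points in [CHMY].)

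### 4.2. (1) implies (3)

A solution $u$ has no interior local minimum, as one sees by testing with a constant. So $u>0$ in $\Omega$.

Suppose (3) fails at $(p,v)$. Then a short horizontal segment $S$, centred at $p$ with direction $v$, satisfies $S\setminus\{p\}\subset\Omega$. Shortening $S$, choose $e$ with $E_e\rho>0$ on $S$. For small $r>0$ the horizontal segment $(re)S$ lies in $\Omega$. Apply Corollary 3.4 to it and let $r\to0$. We find that $u(p)$ is at least the smaller of the values of $u$ at the endpoints of $S$. These are positive, contradicting $u(p)=0$.

### 4.3. Two lemmas

Assume (3) for the rest of this section. Let $k>0$ and $\chi\in C^2$. Where $\nabla\rho\ne0$ and $\nabla(k\rho+\chi)\ne0$, let $\tau$ and $\tau_k$ be the associated unit vectors. Then
$$|\tau_k-\tau|\le\frac{2|\nabla\chi|}{k|\nabla\rho|},\qquad \mathcal M(k\rho+\chi)\le k\mathcal M\rho+4\|\nabla^2\rho\|\frac{|\nabla\chi|}{|\nabla\rho|}+\nabla^2\chi(\tau_k,\tau_k). \tag{4.2}$$

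**Lemma 4.1.** *In normal form, there are $\delta_0,k_0>0$ such that $\mathcal M^+(k\rho-|\xi|^2)\le-3/2$ for $|\xi|\le\delta_0$ and $k\ge k_0$.*

*Proof.* At $\xi=0$ the horizontal Hessian is at most $-2I$, which suffices. For small $\xi\ne0$ and large $k$, the horizontal gradient is nonzero by (4.1), and $|\tau_k-\tau|\le4/(c_0k)$.

Let $\varepsilon\in(0,1)$. For small $\xi$ the form $B=\varepsilon I-D^2f$ is nonnegative. Also $B(\tau,\tau)\ge\varepsilon$, because $H\ge0$. The triangle inequality for $B$ gives
$$B(\tau_k,\tau_k)^{1/2}\ge\sqrt\varepsilon-C_1/k,$$
with $C_1$ independent of $\varepsilon$ and $k$. For $k\ge C_1/\sqrt\varepsilon$ it follows that $k\,D^2f(\tau_k,\tau_k)\le2C_1\sqrt\varepsilon$. Choose $\varepsilon$ so that this is at most $1/2$. The term $-|\xi|^2$ contributes $-2$. ∎

A *leaf* is a maximal integral curve of the $C^1$ field $\sigma_p\tau(p)$ on $\partial\Omega\setminus\mathcal C$. Differentiating $\nabla\rho\cdot\dot\xi=0$ along a leaf gives
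$$\ddot\xi=-HJ\dot\xi. \tag{4.3}$$

**Lemma 4.2.** *$H$ does not vanish identically on any leaf.*

*Proof.* Otherwise the leaf is straight, by (4.3). It is bounded, so by maximality it is an open segment with both endpoints in $\mathcal C$. After a left translation and a rotation, it is $\gamma(r)=(r,0,0)$ for $0<r<\ell$.

Let $\gamma_\varepsilon=(x_\varepsilon,y_\varepsilon,z_\varepsilon)$ be leaves such that $\gamma_0=\gamma$ and $\varepsilon\mapsto\gamma_\varepsilon(\ell/2)$ is a $C^1$ curve transversal to $\gamma$. On each compact subinterval of $(0,\ell)$, both $\gamma_\varepsilon$ and $\dot\gamma_\varepsilon$ are $C^1$ in $(r,\varepsilon)$ for small $\varepsilon$. Put $(W_1,W_2,W_3)=\partial_\varepsilon\gamma_\varepsilon|_{\varepsilon=0}$. The vector $(0,W_2,W_3)$ is tangent to $\partial\Omega$ and is not identically zero.

By (4.3), $\ddot y_\varepsilon=-H\dot x_\varepsilon\le0$ for small $\varepsilon$ of either sign, while $y_0=0$. Hence $W_2=\lim y_\varepsilon/\varepsilon$ is both concave and convex, so it is affine.

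Along horizontal curves, $\zeta=z-xy/2$ satisfies $\dot\zeta=-y\dot x$. Its variation $\vartheta=W_3-rW_2/2$ therefore satisfies $\dot\vartheta=-W_2$. So $\vartheta$ is a nonzero polynomial of degree at most two. At both endpoints the tangent plane is $\{d\zeta=0\}$, so $\vartheta(0)=\vartheta(\ell)=0$. Thus, for some $c\ne0$,
$$\vartheta=cr(\ell-r),\qquad W_2=c(2r-\ell),\qquad W_3=c\ell r/2.$$

Near the origin $\partial\Omega$ is a graph $z=f(\xi)$. For small $r>0$ we have $f(r,0)=0$ and $f_y(r,0)=W_3/W_2$. Hence $f_{xx}(0)=0$ and $f_{xy}(0)=-1/2$. So $D^2f(0)$ is indefinite, contradicting (3). ∎

### 4.4. (3) implies (1)

Let $\mathcal S$ be the family of nonnegative subsolutions of $\mathcal Mu=-1$ in all of $\mathbb H$ that vanish outside $\overline\Omega$. It contains $0$. Choose $R$ with $\overline\Omega\subset\{|\xi|<R\}$. Every $u\in\mathcal S$ satisfies $u\le R^2$. Otherwise $u+|\xi|^2$ would have a local maximum, whereas $\mathcal M^+(-|\xi|^2)\le-2$.

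Let $U$ be the upper semicontinuous envelope of $\sup\mathcal S$. We use the two standard lemmas of Perron's method [CIL, Lemmas 4.2 and 4.4], whose proofs need only the semicontinuity and ellipticity of $\mathcal M^\pm$ (see also [G, §2.4]).

* The envelope of a bounded supremum of subsolutions is a subsolution. Hence $U\in\mathcal S$.
* If the lower envelope $U_*$ fails to be a supersolution at a point, then $U$ can be increased in an arbitrarily small ball about that point while remaining a subsolution. Hence $U_*$ is a supersolution in $\Omega$.

It suffices to show that $U=0$ on $\partial\Omega$. Theorem 2(b) then gives $U\le U_*$, so $U$ is continuous and solves (D).

Since $U=0$ outside $\overline\Omega$, we have:

$(*)$ If $(U-\phi)|_{\overline\Omega}$ has a local maximum at $q$ and $U(q)>0$, then $q$ is a local maximum in $\mathbb H$. Hence $\mathcal M^+\phi(q)\ge-1$.

*Step 1: $U(p)=0$ if $p\in\partial\Omega\setminus\mathcal C$ and $H(p)>0$.* Choose a closed ball $B$ about $p$ on which $\nabla\rho\ne0$ and $\mathcal M\rho<0$. Let $\chi=L|\cdot-p|^2$, with $L$ so large that $\chi>R^2$ on $\partial B$. If $U(p)>0$, the maximum of $U-k\rho-\chi$ on $B\cap\overline\Omega$ is positive. It is then attained in the interior of $B$, at a point where $U>0$. For large $k$, (4.2) contradicts $(*)$.

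*Step 2: $U$ is constant on each leaf.* We use Bony's propagation argument [Bo]. In a neighbourhood $V$ of a noncharacteristic boundary point, take an adapted defining function $\rho$. Then $\nabla\rho\ne0$ and $\mathcal M\rho\le0$ throughout $V$. The set $K=\{0<t\le U\}$ is a weak flow in $V\times(0,\infty)$, and $\rho\ge0$ on $K$. Let $\Sigma=K\cap\{\rho=0\}$.

Suppose a closed Euclidean ball $\{\omega\ge0\}$, where $\omega=r^2-|\cdot-P_1|^2$, meets $\Sigma$ at exactly one point $P_0$, with $\omega(P_0)=0$. For $\lambda>0$, the function $\chi=1-e^{\lambda\omega}$ vanishes at $P_0$ and is positive on the rest of $\Sigma$. So the minimum points of $k\rho+\chi$ on a compact neighbourhood of $P_0$ in $K$ converge to $P_0$ as $k\to\infty$. By (4.2),
$$\chi_t\le C|\nabla\chi|+\nabla^2\chi(\tau,\tau)\quad\text{at }P_0,$$
with $C$ independent of $\lambda$. This gives $\lambda^2(\nabla\omega\cdot\tau)^2\le C'\lambda$ for all $\lambda>0$. Hence $\nabla\omega\cdot\tau=0$ at $P_0$.

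Thus the $C^1$ field $(\sigma_p\tau,0)$ is orthogonal to every exterior normal of $\Sigma$. Bony's theorem [Bo, Théorème 2.1] states that a relatively closed set with this property contains every integral curve of the field that meets it. So $U$ is locally constant along leaves.

Steps 1 and 2 and Lemma 4.2 show that $U=0$ on $\partial\Omega\setminus\mathcal C$.

*Step 3: $U=0$ on $\mathcal C$.* Use the normal form and suppose $U(0)>0$. Let $B$ be a small closed ball about $0$ of radius $\delta\le\delta_0$, with $\delta^2<U(0)$ and $B\cap\mathcal C=\{0\}$. Let $q_k$ maximize $U-k\rho+|\xi|^2$ on $B\cap\overline\Omega$. Then $U(q_k)\ge U(0)-\delta^2>0$ and $\rho(q_k)\to0$. Every limit point of $(q_k)$ is a point of $B\cap\partial\Omega$ where $U>0$. Hence $q_k\to0$. For large $k$, $(*)$ contradicts Lemma 4.1.

This proves Theorem 1. ∎

## 5. Proof of Theorem 3

Extend $u$ by zero to $\mathbb H$. This does not change its Lipschitz constant for a length distance. For $g\in\mathbb H$,
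$$\sup_{p\in\mathbb H}\big(u(gp)-u(p)\big)=\sup_{p\notin\Omega}u(gp). \tag{5.1}$$
Indeed, let $\mu$ be the right-hand side. Then $u(g\,\cdot)\le u+\mu$ outside $\Omega\cap g^{-1}\Omega$, and Theorem 2(b) gives the same inequality inside.

### Parts (a) and (b)

We claim that, for $e\in\mathbb R^3$ and $\Lambda>0$,
$$|u((re)p)-u(p)|\le\Lambda|r|\ \text{ for all }p,r\quad\Longleftrightarrow\quad|E_e\rho|\le\Lambda H|\nabla\rho|\ \text{ on }\partial\Omega\setminus\mathcal C. \tag{5.2}$$

Assume the right-hand condition. At every $p\in\partial\Omega$ there is a unit $v\perp\nabla\rho$ with $|E_e\rho|\le-\Lambda\nabla^2\rho(v,v)$. At characteristic points this follows by taking a limit.

Put $\varrho(q,t)=\rho((-te/\Lambda)q)$. We check that $K=\{\varrho\le0\}$ is a weak flow. At a local minimum of $\phi|_K$ in the interior of $K$, we have $\phi_t=0\le\mathcal M^+\phi$. At one on the boundary, $D\phi=-\mu D\varrho$ for some $\mu\ge0$, and $D^2(\phi+\mu\varrho)\ge0$ on the tangent space. Therefore
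$$\phi_t=\mu E_e\rho/\Lambda\le-\mu\nabla^2\rho(v,v)\le\nabla^2\phi(v,v)\le\mathcal M^+\phi,$$
where the derivatives of $\rho$ are evaluated at $(-te/\Lambda)q$.

For $\varepsilon>0$, the set $K\cap\{0\le t\le u-\varepsilon\}$ is a compact subset of $\Omega\times(0,\infty)$. By Theorem 3.3 it is empty. Hence $u((re)p)\le\Lambda r$ for $p\notin\Omega$ and $r\ge0$. The same holds for $-e$, and (5.1) gives the left-hand condition.

Conversely, assume the left-hand condition, and suppose the right-hand one fails at $p$. Replacing $e$ by $-e$ if necessary, we have $E_e\rho(p)>0$. Then $\Lambda\mathcal M\rho_e(p)>-1$. Choose $\Lambda'>\Lambda$ and a closed ball $B$ about $p$ on which $\Phi=\Lambda'\rho_e-|\cdot-p|^4$ satisfies $\nabla\Phi\neq0$ and $\mathcal M\Phi>-1$.

The compact set $\partial B\cap\{\Phi\ge0\}$ lies in $\Omega$, so $u>T$ on it for some $T>0$. For $\varepsilon>0$, the weak flows $\{t\le\Phi\}$ and $\{t\ge u+\varepsilon\}$ in $(\Omega\cap\operatorname{int}B)\times\mathbb R$ then have compact intersection in $\{t\le T\}$. Theorem 3.3 gives $u\ge\min(\Phi,T)$ in $\Omega\cap B$. At the point $(re)p$, for small $r>0$, this yields $\Lambda r\ge\Lambda'r-O(r^4)$. This contradiction proves (5.2).

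For (a), take $e=(v,0)$ with $|v|=1$, so that $E_e\rho=\tilde\nabla\rho\cdot v$. A continuous function is $\Lambda$-Lipschitz for $\tilde d$ exactly when it is so along all these curves, by approximation with piecewise constant controls.

For (b), take all unit vectors $e$, and note that $|gp-p|$ is comparable to $|g|$ for $p$ in a bounded set.

### Part (c)

Let $H\ge c>0$. By a partition of unity, choose $\rho$ to agree with the normal form in disjoint neighbourhoods
$$V_i=\{|\xi|<\delta_0,\ |f(\xi)-z|<\delta_0\}$$
of the characteristic points, each written in its own normal coordinates. Take $\delta_0$ so small that (4.1) and Lemma 4.1 hold there. Then $\mathcal M\rho\le-cc_0|\xi|$ in $V_i\cap\{\xi\neq0\}$.

Choose $\rho_0<\delta_0$ so small that, on the part of the collar $\Omega_0=\{0<\rho<\rho_0\}$ outside the $V_i$, we have $\nabla\rho\ne0$ and $\mathcal M\rho\le-c_1<0$.

Fix a smooth $\chi_0:\mathbb R^2\to[0,1]$ supported in the unit disc, with $\chi_0=1-|\xi|^2$ for $|\xi|\le1/2$. Let $\delta=M/k$, where $M$ is fixed below and $k$ is large. Put $\chi=\delta^2\chi_0(\xi/\delta)$ in each $V_i$ and $\chi=0$ elsewhere. We estimate $\mathcal M^+(k\rho+\chi)$ in $\Omega_0$:

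* In $V_i\cap\{|\xi|<\delta/2\}$ it is at most $-3/2$, by Lemma 4.1.
* In the rest of $V_i$ it is at most $-cc_0M/2+C$, by (4.1) and (4.2). Here $C$ is independent of $M$ and $k$. Fix $M$ so that this bound is below $-1$.
* Outside the $V_i$ it is at most $-kc_1$.

So for all large $k$, the function $u-k\rho-\chi$ has no local maximum in $\Omega_0$ and is nonpositive on $\partial\Omega_0$. Thus $u\le k\rho+M^2/k^2$ in $\Omega_0$. Taking $k=\rho^{-1/3}$ gives $u\le C\rho^{2/3}$ near $\partial\Omega$. By (5.1), $|u(gp)-u(p)|\le C|g|^{2/3}$, so $u\in C^{0,2/3}(\overline\Omega)$.

For optimality, consider the Pansu ball. It has $C^2$ boundary, two characteristic points and constant $H>0$ (see [BFF]). With its north pole at the origin, it contains $\{z<-C_0|\xi|^3\}$ near $0$, for some $C_0$. We use a vertical translate of the explicit solution of [FLM]:
$$w=|\xi|^4+12t|\xi|^2+12t^2+16(z+d)^2+8\varepsilon(z+d).$$
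It satisfies $\nabla^2w=w_tI$, so it solves (P). Let $d=(1+512C_0^4)\varepsilon^3$. On the compact set $\{w(\cdot,0)\le0\}$,
$$z\le-d-|\xi|^4/(8\varepsilon)<-C_0|\xi|^3.$$
This set shrinks to the origin as $\varepsilon\to0$, so it lies in $\Omega$ for small $\varepsilon$. It contains $\{w(\cdot,t)\le0\}$ for all $t\ge0$, and $u$ has a positive minimum on it. By Theorem 3.3, $\{w\le0\}$ and $\{u\le t\}$ are disjoint in $\Omega\times(0,\infty)$.

For small $\varepsilon$ we have $w<0$ at $\xi=0$, $z=-2d$, $t=\varepsilon^2/2$. Hence $u(0,0,-2d)>\varepsilon^2/2$, which is a fixed multiple of $d^{2/3}$. ∎

## 6. A strictly mean-convex domain with no arrival time

**Proposition 6.1.** *There is a solid torus with $C^2$ boundary and $H\ge c>0$ on $\partial\Omega\setminus\mathcal C$ for which (D) has no solution.*

*Proof.* We modify and close up a tube that appears in [KLZZ] as an example of failure of horizontal convexity.

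The closed curve $\theta\mapsto(\sin\theta,\ \sin2\theta,\ \cos\theta-\frac13\cos^3\theta)$ is regular, horizontal and embedded. Apply a large dilation $(\xi,z)\mapsto(\lambda\xi,\lambda^2z)$. Parametrize the resulting curve $\Gamma$ by the arclength $x$ of its planar projection. Let $n(x)$ be $J$ applied to the unit tangent of the projection, and let $\kappa(x)$ be its curvature. Then $\kappa,\kappa'\to0$ uniformly as $\lambda\to\infty$.

For large $\lambda$, the map $(x,y,\zeta)\mapsto\Gamma(x)\,(y\,n(x),\zeta)$ is an embedding on $\{|y|,|\zeta|\le2\}$, by the tubular neighbourhood theorem and scaling. In these coordinates the volume element is $(1-\kappa y)\,dx\,dy\,d\zeta$. An orthonormal horizontal frame is
$$\frac{\partial_x-y(1-\kappa y/2)\,\partial_\zeta}{1-\kappa y},\qquad\partial_y.$$

Let $\Omega=\{\rho>0\}$, where $\rho=1-\frac12y^2-\frac13|y|^3-\zeta^2\in C^2$. In this frame,
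$$\nabla\rho=-yV,\qquad V=\Big(-2\zeta\,\frac{1-\kappa y/2}{1-\kappa y},\ 1+|y|\Big)\ne0.$$
So $\mathcal C$ consists of the two closed curves $\{y=0,\ \zeta=\pm1\}$.

On each closed side $\pm y\ge0$, the curvature $H=\pm\operatorname{div}(V/|V|)$ extends to a continuous function of $(y,\zeta,\kappa,\kappa')$. At $\kappa=\kappa'=0$ it equals
$$\frac{2|y|(1+|y|)^2+4\zeta^2}{\big((1+|y|)^2+4\zeta^2\big)^{3/2}},$$
which has a positive minimum on $\{\rho=0\}$. Hence $H\ge c>0$ for large $\lambda$. Since $\mathcal C$ is infinite, Theorem 1 shows that (D) has no solution. ∎
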